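# Great Sphere Arrangements and the Ramification Conjecture

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the universal cover of Euclidean space branched along the codimension-two fixed subspaces of a discrete group of isometries. Panov and Petrunin conjectured that this space is CAT(0), and that removing its branch locus does not change its homotopy type. We prove the conjecture for every group in every dimension. The method is to decrease the cone angles of a spherical orbifold. We show that this can be done without increasing any distance, and that in the irreducible case it can be continued until all lengths tend to zero. In particular, the complement of the codimension-two fixed subspaces is always aspherical.

# Chapter 1. Introduction

Branched covers are a basic source of non-positively curved spaces. For example, a cover of Euclidean space branched along disjoint flats of codimension two is locally CAT(0). When the flats meet, one must decide whether a cover of the round sphere, branched along great spheres, has a closed geodesic shorter than $2\pi$. This is delicate even for three great circles in $S^3$ [CD93]. Here we answer the question whenever the great spheres are the rotation axes of a finite group.

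## 1.1 The ramification conjecture

Let $\Gamma$ act properly discontinuously on $\mathbb R^m$ by orientation-preserving isometries. A *hyperline* of $\Gamma$ is a flat of codimension two fixed pointwise by a non-trivial element. Let $M_\Gamma$ be the complement of the hyperlines, and let $\mathrm{Ram}_\Gamma$ be the metric completion of its universal cover $\widetilde M_\Gamma$. The *ramification conjecture* [PP16, Conjecture 1.1] asserts that

(a) $\mathrm{Ram}_\Gamma$ is CAT(0), and

(b) the inclusion $\widetilde M_\Gamma\to\mathrm{Ram}_\Gamma$ is a homotopy equivalence.

It generalizes a conjecture of Allcock [All13], which is related to one of Charney and Davis [CD95]. Panov and Petrunin proved it for the orientation-preserving subgroups of reflection groups, for $\Gamma\cong\mathbb Z_2^k$, for $m\le3$, and for actions on $\mathbb R^4$ that preserve a complex structure. More recently they showed that the ramification of the braid arrangement has no geodesic loops [PP26].

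In chapter 4 we prove (a) and (b) for all $\Gamma$ and all $m$. The proof uses neither a complex structure nor a classification of groups. This matters because many groups generated by rotations are neither complex reflection groups nor rotation subgroups of real reflection groups. Examples are $A_5$ acting on $\mathbb R^5$ and $\mathrm{PSL}_2(7)$ acting on $\mathbb R^6$; see [LM16].

## 1.2 Connections with great circle links

Motivating examples come from the work of Walsh [Wal03, Wal05]. A two-bridge knot is the singular set of a spherical orbifold with dihedral group. Walsh studies the knot and its fillings by lifting it to the round $S^3$, where it becomes a link $\mathbf D_{p/q}$ of great circles. There the angle around any one component fibers the complement. For $p\not\equiv\pm1 \pmod q$, these dihedral groups already lie outside the four cases of [PP16].

There are similar angle functions in every dimension, and we use all of them at once. Let $\rho_H,\theta_H$ be polar coordinates around a hyperline $H$ of a finite group. Subtracting a small multiple of

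$$k=2\sum_H\rho_H^2\,d\theta_H^2$$

from the round metric decreases the cone angles and, to first order, keeps the curvature equal to one. It visibly increases no length.

In chapter 2 we continue this first-order deformation to an actual one. Once the angles have changed, the round cover is gone, and we construct the replacement for $k$ with the heat equation. In chapter 3 we show that, in the irreducible case, all lengths tend to zero at the end of the deformation. Great circle links are the one case that needs a separate argument. In chapter 4 we show that a short closed geodesic in the branched cover would have to survive to the end, which is impossible.

Several ingredients come from elsewhere. Deforming cone angles is Thurston's method, developed in dimension three by Hodgson and Kerckhoff [HK98], by Weiss [Wei05], and for two-bridge links by Porti [Por04]. For complex reflection groups such deformations were constructed in [CHL05]. Our vanishing theorem is a twisted form of Cheeger's [Che86], and the bound $\pi$ on the angles enters as it does in [Wei05]. The tensor $R$ of section 2.4 is modelled on the curvature of an expanding Ricci soliton. Following a short loop through a family of metrics is an idea based on [Bow95], and is proposed for a different family in the postscript of [PP26].

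# Chapter 2. Decreasing the Cone Angles

In this chapter we deform an arbitrary spherical polyhedral space whose cone angles are at most $\pi$. No group is involved.

## 2.1 Admissible spaces

**Definition 2.1.** Let $\Sigma$ be a finite complex of spherical simplices which is a connected, closed, oriented pseudomanifold of dimension $n\ge2$, with connected links in codimension at least two. We call $\Sigma$ *admissible* if the total angle $\alpha_\sigma$ around each $(n-2)$-simplex $\sigma$ is either $2\pi$ or at most $\pi$. Angles of the second kind are *singular*. A circle is admissible if its length is $2\pi$ or at most $\pi$; in the second case its length counts as a singular angle.

Joins and links of admissible spaces are admissible. An admissible space is an Alexandrov space of curvature at least one, so the theorems of Toponogov and Bishop–Gromov apply [BGP92]. By Gauss–Bonnet, an admissible surface is a round sphere, the suspension of a circle, or a doubled triangle. It is determined by its angles.

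Let $\Sigma^\circ$ be the set where $\Sigma$ is locally isometric to $S^n$, and let $Z$ be its complement. A shortest path that ends in $\Sigma^\circ$ lies in $\Sigma^\circ$, except perhaps for its initial point. Since $Z$ has codimension at least two, compactly supported sections over $\Sigma^\circ$ are dense in the Sobolev space $H^1$.

Put $m=n+1$. Let $K$ be the Euclidean cone over $\Sigma$, with tip $o$ and position vector field $x$. Let $K^\circ$ be the open cone over $\Sigma^\circ$. Its tangent bundle $E$ is flat, and we use the same letter for the restriction to $\Sigma^\circ$. We identify $\Lambda^2\mathbb R^m$ with $\mathfrak{so}(m)$ by $\langle\zeta v,w\rangle=\langle\zeta,v\wedge w\rangle$. The holonomy around $\sigma$ is $\exp(\alpha_\sigma J_\sigma)$, where $J_\sigma$ is the unit bivector normal to $\sigma$.

Let $\Delta=-\nabla^*\nabla$ be the Friedrichs Laplacian on a tensor bundle over $K^\circ$. We use two standard facts.

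**(H1)** The operator $e^{\tau\Delta}$ averages parallel transports along Brownian paths [Gün17]. Hence it preserves sections with values in an $SO(m)$-invariant closed convex cone, and $|e^{\tau\Delta}\omega|\le e^{\tau\Delta}|\omega|$. If $f$ is invariant, concave and homogeneous of degree one, then $f(e^{\tau\Delta}\omega)\ge e^{\tau\Delta}f(\omega)$.

**(H2)** The scalar heat kernel $p_\tau(y,y')$ is continuous on $K$. It lies between two expressions of the form $c_1e^{-c_2d(y,y')^2/\tau}/\mathrm{Vol}\,B(y,\sqrt\tau)$, with positive constants depending only on $m$ [KMS01, JLZ16]. For $y=o$ it is the Euclidean kernel multiplied by $\mathrm{Vol}\,S^n/\mathrm{Vol}\,\Sigma$.

## 2.2 A vanishing theorem

**Lemma 2.2.** *Let $\Sigma$ be admissible. For each $q$, the operator $D=d+\delta$ on compactly supported $\Lambda^qE$-valued forms on $K^\circ$ is essentially self-adjoint. Consequently $e^{\tau\Delta}$ commutes with $d$ and $\delta$.*

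Everything is flat, so $D^2=\nabla^*\nabla$ and the minimal domain of $D$ is $H^1$. Thus the first statement says that the maximal domain is also $H^1$, and it implies the second. In polar coordinates,

$$D=\gamma\Big(\partial_r+\frac1r\big(\tfrac n2+B\big)\Big).$$

Here $\gamma$ is Clifford multiplication by $\partial_r$, and $B$ is a symmetric elliptic operator on $\Sigma^\circ$ that anticommutes with $\gamma$.

We use induction on $n$. Away from $o$, the cone is either smooth or locally the product of a line with the cone over a link. By induction and the Fourier transform along the line, the maximal domain is locally $H^1$ there. Therefore $B$ is essentially self-adjoint with domain $H^1(\Sigma)$. Its spectrum is discrete and symmetric about zero. By separation of variables, $D$ is essentially self-adjoint if $B$ has no eigenvalue in $(-\frac12,\frac12)$ [BS88]. We show that every eigenvalue $b$ satisfies

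$$|b|\ge n/2.\tag{2.1}$$

Suppose $B\phi=b\phi$ with $-n/2<b\le0$, and put $\nu=-b-n/2$. Then $-n/2\le\nu<0$ and $D(r^\nu\phi)=0$. Since $r^\nu\phi$ is harmonic and $\phi\in H^1$,

$$\|\nabla\phi\|^2=\nu(\nu+n-1)\|\phi\|^2.$$

For $n\ge2$ this forces $n=2$, $\nu=-1$ and $\nabla\phi=0$. But then $D(r^{-1}\phi)=-r^{-2}\gamma\phi\ne0$.

For $n=1$, let $\alpha$ be the length of $\Sigma$ and let $z$ be a flat complex coordinate. A homogeneous solution is a sum of terms $z^\nu\omega\otimes e$ and their conjugates. Here $\omega$ is $dz$ or a constant even form, and $e\in\Lambda^q\mathbb C^2$ has rotation weight $0$ or $\pm1$. Such a term is single-valued only if $(\nu+w)\alpha\in2\pi\mathbb Z$, where $w\in\{-1,0,1,2\}$ is the weight of $\omega\otimes e$. Now $\nu+w$ is a non-integer in $(-2,2)$, so this is impossible when $\alpha\le\pi$ or $\alpha=2\pi$. $\Box$

Fix a triangulation of $\Sigma$. To each simplex attach the coinvariants of $\Lambda^q\mathbb R^m$ under the holonomy of the regular part of its open star. These spaces are the coefficients of a simplicial chain complex. We write $H_p(\Sigma;\Lambda^qE)$ for its homology.

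**Lemma 2.3.** *$H_p(\Sigma;\Lambda^qE)=0$ for $0<p<n$.*

By the previous proof, $d+\delta$ on $\Sigma^\circ$ is essentially self-adjoint with discrete spectrum. So the $L^2$-cohomology of $\Sigma$ with coefficients in $\Lambda^qE$ consists of harmonic forms. A harmonic $p$-form pulls back to a solution $r^{-p}\phi$ of $D$ on the cone, for which $b=p-n/2$. By (2.1), the $L^2$-cohomology vanishes for $0<p<n$.

Now use Cheeger's local calculation [Che80], which applies unchanged to flat orthogonal coefficients. The $L^2$-cohomology of the product of a ball with a finite cone over $L^l$ is that of $L$ in degrees less than $(l+1)/2$, and is zero in the other degrees. By the first paragraph, applied to the links, it vanishes in all positive degrees.

Thus the $L^2$ de Rham complex is a fine resolution of the sheaf of parallel sections. The cohomology of this sheaf is computed by simplicial cochains with coefficients in the invariants of the local holonomy. That complex is dual to ours. $\Box$

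## 2.3 Changing the angles

**Lemma 2.4.** *Let $\Sigma$ be admissible, with $n\ge3$, and let $\ell_0$ be the list of edge lengths of a triangulation. Let $\alpha(t)$ be its list of angles, with the singular ones multiplied by $e^{-t}$. Near $(\ell_0,0)$, the pairs $(\ell,t)$ such that $\ell$ has angles $\alpha(t)$ form a smooth manifold, on which $t$ is a submersion.*

Let $\Theta(\ell)$ be the list of angles of $\ell$. For a list $e=(e_\sigma)$ of real numbers, let $\partial e$ be the boundary of the $\Lambda^2E$-valued chain $\sum e_\sigma J_\sigma[\sigma]$ in $\Sigma$. We will show:

1. The image of $d\Theta$ at $\ell_0$ contains $\ker\partial$.
2. For $e=\Theta(\ell)-\alpha(t)$ we have $|\partial e|\le o(1)|e|$ as $(\ell,t)\to(\ell_0,0)$.

Granting these, let $\Pi$ be the orthogonal projection onto $\ker\partial$. By 1, the equation $\Pi e=0$ defines a manifold on which $t$ is a submersion. On this manifold $|e|\le C|\partial e|$, so $e=0$ by 2.

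To prove 1, let $\partial e=0$. By lemma 2.3, $\sum e_\sigma J_\sigma[\sigma]$ is the boundary of an $(n-1)$-chain $\sum\zeta_f[f]$. Fix a vertex $v$. We have $J_\sigma v=0$ whenever $v\in\sigma$. Hence the vectors $\zeta_fv$, for $f\ni v$, form an $(n-2)$-cycle on the link of $v$, with coefficients in $v^\perp$. This cycle bounds, by lemma 2.3 for the link with $q=1$.

So each $n$-simplex at $v$ can be given a vector in $v^\perp$, in such a way that the vectors on the two sides of $f$ differ by $\zeta_fv$. Use these vectors as velocities for the vertices of each $n$-simplex separately. The two motions of a face $f$ differ by the infinitesimal isometry $\zeta_f$, so the variation of each edge length is well defined. The variation of the angle at $\sigma$ is, up to an overall sign, the $J_\sigma$-component of the sum of the $\zeta_f$ around $\sigma$. This is $e_\sigma$.

To prove 2, consider the link of an $(n-3)$-simplex. It is a two-sphere with vertices $v_\sigma$. The corresponding component of $\partial e$ is the class of $\sum e_\sigma v_\sigma$ in the coinvariants of $\mathbb R^3$. For every $\ell$, the rotations through $\Theta_\sigma(\ell)$ about the suitably developed vertices have product one.

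If the link has no singular vertex, this relation gives $\sum e_\sigma v_\sigma=o(|e|)$. If it has three, the coinvariants are zero. If it has two, say $v_1$ and $v_2=-v_1$, the coinvariants are $\mathbb Rv_1$. Solve the relation for the rotation about $v_2$ and compare rotation angles. The two target angles are equal, so we obtain $\sum e_\sigma\langle v_\sigma,v_1\rangle=o(|e|)$. $\Box$

## 2.4 The heat equation and the decrease of distances

Consider admissible metrics $g_t$ on a fixed triangulation, with $n\ge2$. We call the family *smooth of rate $a$* if the edge lengths are smooth in $t$, the angles $2\pi$ are constant, and the singular angles satisfy $\dot\alpha=-a\alpha$. Only $a=0$ and $a=1$ will occur. Put

$$A=\frac{2a}{(n-1)\mathrm{Vol}\,\Sigma}\sum_{\sigma\ \mathrm{singular}}\alpha_\sigma\mathrm{Vol}\,\sigma .$$

Choose developing maps $\mathrm{dev}_t$ from the universal cover of $\Sigma^\circ$ to $S^n$, smooth in $t$, with holonomies $h_t$. Put $z(\gamma)=\dot h(\gamma)h(\gamma)^{-1}$. We call a $\Lambda^2\mathbb R^m$-valued function $F$ on the cover *equivariant* if

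$$F(\gamma y)=h(\gamma)F(y)-z(\gamma).$$

Then $dF$ is a closed $\Lambda^2E$-valued one-form on $\Sigma^\circ$.

Let $\mathcal R$ be the closed convex cone of sums $\sum J_i\otimes J_i$, where the $J_i$ are decomposable bivectors. Its elements are algebraic curvature tensors.

**Lemma 2.5.** *At each time of a smooth family there are $\mathcal R$-valued sections $R(\tau)$ over $K^\circ$, for $\tau>0$, with the following properties.*

1. *$R(\tau+s)=e^{s\Delta}R(\tau)$, and $R(\lambda^2\tau)(\lambda y)=\lambda^{-2}R(\tau)(y)$.*
2. *The trace $u$ of $R$ is $e^{\tau\Delta}\mu$, where $\mu$ is the sum over singular $\sigma$ of $a\alpha_\sigma$ times the volume measure of the cone over $\sigma$. Moreover $u\le A/4\tau$.*
3. *The non-negative tensor*
$$k(v,w)=\int_0^\infty R(\tau)(x\wedge v,x\wedge w)\,\frac{d\tau}\tau$$
*on $\Sigma^\circ$ has constant trace $A$.*
4. *There is an equivariant function $F_1$ such that the vector field $\eta=-F_1\,\mathrm{dev}$ satisfies $\mathcal L_\eta g=-k$.*

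We begin with the angle functions. If $\theta$ is the angle around a singular $\sigma$, then $a\theta J_\sigma$ plus a suitable constant is equivariant near $\sigma$. Near the other simplices of codimension at most two, constants will do. Let $\beta$ be the distance to the $(n-3)$-skeleton, with $\beta=1$ if $n=2$. Off that skeleton, patch these functions together by a partition of unity whose gradient is $O(1/\beta)$.

We obtain an equivariant $F$. The form $\Omega_0=dF$ equals $aJ_\sigma\,d\theta$ wherever the distance to a singular $\sigma$ is less than a small multiple of $\beta$, and it is $O(1/\beta)$ elsewhere. Pull it back to the cone, where it is locally integrable, and set

$$\Omega=e^{\tau\Delta}\Omega_0,\qquad R=d\Omega .$$

Let $\chi_\epsilon$ be a cut-off function at angular distance $\epsilon$ from $Z$ and the $(n-3)$-skeleton, and at radii $\epsilon$ and $1/\epsilon$. By lemma 2.2,

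$$R=\lim_{\epsilon\to0}e^{\tau\Delta}(d\chi_\epsilon\wedge\Omega_0).$$

By (H1) and (H2) we may discard terms that tend to zero in $L^1$ with Gaussian weight. The radial cut-offs give such terms, since $m\ge3$. So does the region $\beta=O(\epsilon)$, where the form is $O(\epsilon^{-2})$ on a volume $O(\epsilon^3)$. What remains is, up to a relative error $O(\epsilon)$, a non-negative multiple of $J_\sigma\otimes J_\sigma$ near each singular $\sigma$. Its transverse mass tends to $a\alpha_\sigma$. Hence $R$ takes values in $\mathcal R$ and $u=e^{\tau\Delta}\mu$. Property 1 follows, since $\Omega_0$ is invariant under dilations.

Next, $[\Delta,i_x]=-2\delta$, and $\delta$ commutes with the semigroup. Duhamel's formula gives

$$(i_x-2\tau\delta)\,e^{\tau\Delta}\omega=e^{\tau\Delta}i_x\omega$$

for compactly supported $\omega$. Apply this to $\chi_\epsilon\Omega_0$ and to its differential. Since $i_x\Omega_0=0$, in the limit

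$$i_x\Omega=2\tau\,\delta\Omega,\qquad i_xR=2\tau\,\delta R.\tag{2.2}$$

The tensor $R$ satisfies both Bianchi identities, because it lies in $\mathcal R$ and is closed. So its Ricci contraction has divergence $du$. Contracting the second equation of (2.2) and using property 1, we get

$$0\le\mathrm{Ric}(x,x)=-2\tau\,du(x)=4\tau\,\partial_\tau(\tau u).$$

At a point of $K^\circ$, the function $\tau u$ therefore increases from $0$ to $u(1)(o)$, which equals $A/4$ by (H2). This completes 2. Integration against $d\tau/\tau$ gives 3.

Finally, $\Omega=O(\tau^{-1/2})$ at a fixed point as $\tau\to\infty$, so $\delta\Omega=O(\tau^{-3/2})$ by (2.2). Thus

$$F_1=F-\int_0^\infty\delta\Omega\,d\tau$$

is defined and equivariant. Integrating $\partial_\tau\Omega=-d\delta\Omega-\delta R$ gives

$$dF_1=\int_0^\infty\delta R\,d\tau=\int_0^\infty i_xR\,\frac{d\tau}{2\tau}.$$

This form is smooth on all of $\Sigma^\circ$, so $F_1$ extends over the regular part of the skeleton. Since $F_1$ is skew-symmetric,

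$$2\langle\nabla_v\eta,v\rangle=-2\langle dF_1(v),x\wedge v\rangle=-k(v,v).\qquad\Box$$

Let $\kappa(t)\ge0$ be the largest constant for which $k\ge\kappa g$ at time $t$.

**Lemma 2.6.** *The members of a smooth family can be identified by homeomorphisms that preserve $Z$ and the normalized volume measure, so that for $s<t$*

$$e^{-\frac12\int_s^tA}\,d_s\ \le\ d_t\ \le\ e^{-\frac12\int_s^t\kappa}\,d_s,\qquad \frac{\mathrm{Vol}\,\Sigma_t}{\mathrm{Vol}\,\Sigma_s}=e^{-\frac12\int_s^tA}.\tag{2.3}$$

*In particular, the members of a family of rate zero are isometric.*

We may choose $F$ continuously in $t$. The heat semigroup is a limit of Dirichlet semigroups on compact domains, and these depend continuously on $t$. So $\eta_t$ is Borel in $t$. It is smooth in space, with locally uniform bounds.

Move each point $y_t$ of $\Sigma^\circ$ so that $\mathrm{dev}_t(y_t)$ has velocity $\eta_t$. Equivariance makes this rule independent of the lift. Along the motion the metric tensor has derivative $-k$, and volume is multiplied by the constant in (2.3).

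The velocity relative to the triangulation has bounded symmetrized derivative on each simplex, so it is bounded. Also $1/d(\cdot,Z)$ is integrable. By Fubini's theorem, $\log d(y_t,Z)$ has finite variation for almost every initial point. So almost every trajectory stays in $\Sigma^\circ$, in both directions of time.

A shortest path between two such trajectories lies in $\Sigma^\circ$, and can itself be moved for a short time in either direction. Since $\kappa g\le k\le Ag$, we obtain (2.3) for these trajectories. The maps therefore extend to bi-Lipschitz homeomorphisms.

Over short times these maps nearly preserve volume density. The density is constant on each open simplex, continuous in $t$, and less than one exactly on $Z$. Hence $Z$ is preserved. $\Box$

## 2.5 The deformation

**Definition 2.7.** A *deformation* of $\Sigma_0$ is a Gromov–Hausdorff continuous family of admissible $n$-dimensional spaces $\Sigma_t$, $0\le t<T$, with the following property. For each $s$, it is isometric on some interval $[s,s+\epsilon)$ to a smooth family of rate one. For a circle, we multiply a singular length by $e^{-t}$.

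**Theorem 2.8.** *Every admissible space has a maximal deformation, unique up to isometry. For $n\ge2$:*

1. *The $\Sigma_t$ are given by metrics $d_t$ on $\Sigma_0$ which have the same singular set and normalized volume measure, and which satisfy (2.3).*
2. *The links of any point in these metrics form a deformation.*
3. *If there is a singular angle, then $\mathrm{Vol}\,\Sigma_t\to0$ as $t\to T$.*

For $n\le2$, local existence and uniqueness are elementary. For $n\ge3$, local existence is lemma 2.4. After a common subdivision, two smooth families issuing from the same space are two curves in the manifold of that lemma. For small $t$ they are joined by a path in a level set of $t$, and such a path is a family of rate zero. So they are isometric. Continuity now gives uniqueness for all $t$.

Cover $[0,T)$ by a well-ordered sequence of half-open intervals on which the family is smooth, and compose the maps of lemma 2.6. At a limit time the volumes converge to that of the limit space [BGP92]. So by (2.3) the metrics converge in the bi-Lipschitz sense, and the construction continues.

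We claim that each point $y$ has a conical ball of radius independent of $t$, as long as the volume is bounded below. Let $U$ be a conical neighborhood of $y$ for $d_0$. By (2.3) it contains a $d_t$-ball $B$ about $y$ of fixed radius. The developing map of $d_t$ on the universal cover of $U\setminus Z$ extends to the point over $y$, and the image of that point is fixed by the local holonomy.

Spherical distance from this image is therefore a function on $U\setminus Z$. On $B\setminus Z$ it equals $d_t(y,\cdot)$, because shortest paths from $y$ to regular points develop to arcs of great circles. Hence $d_t(y,\cdot)$ has the same Laplacian there as in the round sphere. Since $Z$ has codimension at least two, integration gives equality in the Bishop–Gromov inequality on $B$. By the equality case [LR12], the ball of half the radius is conical. This proves the claim.

It follows that the link of $y$ varies continuously, at limit times as well. This completes 1.

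For 2, suppose $y$ lies in an open simplex $\sigma$ at time $s$. For slightly later times it lies in a simplex that contains $\sigma$ and had the same density at time $s$. By the equality case again, that simplex has the same point links as $\sigma$ at time $s$. These links evolve in smooth families of rate one, which agree by uniqueness.

For 3, suppose the volume is bounded below. Then $T<\infty$, since a cone angle $\alpha$ gives $\mathrm{Vol}\,\Sigma_t\le(\alpha/2\pi)\mathrm{Vol}\,S^n$. The metrics converge in the bi-Lipschitz sense to a metric $d_T$ in which every point has a conical ball. A compact length space with this property is polyhedral [LP15].

The limit has curvature at least one, and its links are limits of links. Outside a set of codimension three, its points are regular or have cone angle $e^{-T}\alpha_\sigma$. So it is admissible and the deformation extends, contrary to maximality. $\Box$

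# Chapter 3. Collapse

In this chapter $\Gamma$ is a finite subgroup of $SO(V)$, where $\dim V=m\ge2$, and $\Sigma_t$ is the deformation of $S(V)/\Gamma$. We determine what happens as $t\to T$.

## 3.1 Families of planes

A *rotation in a plane* $P$ is an element of $SO(V)$ that fixes $P^\perp$ pointwise. We call it *oblique* if its angle lies in $(0,\pi)$. A family of planes is *irreducible in* $V$ if it spans $V$ and cannot be divided into two non-empty, mutually orthogonal parts. Any family divides into parts that are irreducible in mutually orthogonal subspaces. We call these subspaces its *blocks*.

**Lemma 3.1.** *Let $U\subset\Lambda^2V$ be a non-zero subspace spanned by decomposable bivectors. Suppose $U$ is invariant under an oblique rotation in each plane of an irreducible family. Then no non-zero decomposable bivector is orthogonal to $U$.*

A rotation through $\alpha$ acts on $\Lambda^2V$ with eigenvalues $1$ and $e^{\pm i\alpha}$. For an oblique rotation these are distinct. So $U$ is invariant under all rotations in the given planes.

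We claim that the closed group they generate is transitive on $S(V)$. Add the planes one at a time. Suppose we have a group transitive on $S(W)$ and trivial on $W^\perp$. Let $P$, with bivector $J$, be a plane neither contained in $W$ nor orthogonal to it.

There is a unit vector $y\in W+P$, orthogonal to $W$, such that $Jy$ has non-zero projection to $W$. The tangent space at $y$ to the orbit of the enlarged group contains $Jy$ and is invariant under the old group. So it contains $W$. If $\dim(W+P)=\dim W+2$, then in addition $Jy\notin W$. In either case the orbit is open and closed in $S(W+P)$, and the claim follows.

Therefore $\dim Uy$ is the same for all $y\ne0$. If $\zeta\in U$ and $\zeta y=0$, then $\zeta v\in U(y+\epsilon v)$ for all $v$ and all $\epsilon\neq0$. Letting $\epsilon\to0$ gives $\zeta v\in Uy$.

The planes of the decomposable elements of $U$ span $V$. Let $W$ be a maximal proper subspace spanned by some of them, and take a non-zero $y\perp W$. We have just seen that $W\subset Uy$. Either $W$ has codimension one, or it is complementary to the plane of some $J\in U$. In the second case $Jy\notin W$. So $Uy=y^\perp$ for this $y$, and hence for all $y\ne0$. This is the assertion. $\Box$

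Let $\mathcal P$ be the family of planes normal to the hyperlines of $\Gamma$. Write $V=V_0\oplus V_1\oplus\dots\oplus V_p$, where $V_1,\dots,V_p$ are its blocks. The rotations in $\Gamma$ generate a product $\Gamma'=\Gamma_1\times\dots\times\Gamma_p$.

Let $\widehat\Sigma_t$ be the sphere $S(V)$ with the metric lifted from $\Sigma_t$. It has curvature at least one, and cone angle $2\pi e^{-t}$ along each hyperline. For $m\ge3$ it is the universal orbifold cover of $\Sigma_t$, where a face of angle $2\pi e^{-t}/j$ is given order $j$.

**Lemma 3.2.** *Replacing $\Gamma$ by $\Gamma'$ does not change $\widehat\Sigma_t$. This space is the join of $S(V_0)$ with the corresponding spaces for $\Gamma_1,\dots,\Gamma_p$.*

The lifted metrics on $S(V)/\Gamma'$ form a deformation. So do the joins of the deformations of the factors, until the volume of one factor tends to zero. Now apply uniqueness. $\Box$

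By theorem 2.8(2), we may apply this lemma to the stabilizer of a point. Near that point, the intersection of the hyperlines through it is totally geodesic, and $\widehat\Sigma_t$ is locally the join of this intersection with a deformed normal sphere.

*For the rest of this chapter $\mathcal P$ is irreducible in $V$.*

For $Q\in\mathcal R$, let $\sec Q$ be the minimum of $Q(J,J)$ over unit decomposable $J$. This is a concave function. The image of $Q$ is spanned by decomposable bivectors, so lemma 3.1 is a criterion for $\sec Q>0$.

For $m\ge3$ and $0<\rho\le1$, define a section over $\Sigma_t$ by

$$Q_\rho(y)=R(1)(\rho y)/A .$$

We write $\operatorname{avg}$ for the average over $\Sigma_t$.

**Lemma 3.3.** *There are positive constants $c,C$, depending only on $m$, such that*

$$c\le\operatorname{tr}Q_\rho\le\tfrac14,\qquad
\int_0^1\operatorname{avg}|\nabla Q_\rho|^2\,\frac{d\rho}\rho\le C,\qquad
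\kappa\ge cA\int_0^1\operatorname{avg}(\sec Q_\rho)\,\rho^n\,d\rho .$$

The first estimate follows from lemma 2.5(2) and (H2).

For the second, integrate $(\Delta-\partial_\tau)|R|^2=2|\nabla R|^2$ against the backward heat kernel at $o$. Since $|R|\le A/4\tau$, this gives

$$\int_0^{1/2}\!\!\int_Kp_s(o,\cdot)\,|\nabla R(1-s)|^2\le CA^2 .$$

Use the scaling in lemma 2.5(1) to express the tangential derivatives in terms of $Q_\rho$. Keeping only the times $\rho^2/4\le s\le\rho^2/2$ gives the estimate.

For the third, keep only $2\le\tau\le3$ in the integral defining $k$. By (H1), $\sec R(\tau)\ge e^{(\tau-1)\Delta}\sec R(1)$. By (H2), the kernel here is at least $c/\mathrm{Vol}\,\Sigma_t$ on the closed unit ball. $\Box$

**Lemma 3.4.** *For every $t_1>0$ there is an $\epsilon>0$ such that $\operatorname{diam}\Sigma_t\le\pi/2-\epsilon$ for all $t\ge t_1$. If $m\ge3$, we may also assume that the first non-zero eigenvalue satisfies $\lambda_1(\Sigma_t)\ge2m+\epsilon$.*

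The case $m=2$ is clear. Let $m\ge3$. Since $\Gamma$ fixes no non-zero vector, $\operatorname{diam}\Sigma_0\le\pi/2$ and $\lambda_1(\Sigma_0)\ge2m$. By theorem 2.8(1), it suffices to show that $\kappa(t)>0$ for small $t>0$.

For such $t$, the holonomy contains oblique rotations in planes close to those of $\mathcal P$. These planes still form an irreducible family. By the strong maximum principle and scaling, the kernel of $R$ is a parallel subbundle. So the image of $R$ is invariant under the holonomy. Lemma 3.1 gives $\sec R>0$, and lemma 3.3 gives $\kappa>0$. $\Box$

## 3.2 Tubes

Let $m\ge3$. Choose a maximal proper subspace $W\subset V$ in which some subfamily of $\mathcal P$ is irreducible. Some plane of $\mathcal P$ is neither contained in $W$ nor orthogonal to it. By maximality, every such plane spans $V$ together with $W$. So $\dim W\ge m-2$.

The sphere $S=S(W^\perp)$ is a pair of points or a great circle, and every hyperline that meets it contains it. Thus $Y=\Gamma S$ is a disjoint union of points or closed geodesics in $\widehat\Sigma_t$.

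Let $\Gamma_W$ be generated by the rotations of $\Gamma$ whose planes lie in $W$. Let $L_t$ be the deformation of $S(W)/\Gamma_W$. Near $Y$ the metric is locally

$$\cos^2\!\rho\,ds^2+d\rho^2+\sin^2\!\rho\;g_{\widehat L_t},$$

where the first term is absent if $Y$ is finite. Let $r=r(t)\le\pi/4$ be the largest radius for which the normal exponential map identifies the open $r$-neighborhood of $Y$ with this model. We call that neighborhood the *tube*, and the sets where $s$ and $\rho$ are constant its *slices*.

**Lemma 3.5.** *For every $t_1>0$ there are $c,C>0$ with the following property. For $t\ge t_1$, every point of $\widehat\Sigma_t$ is within $Cr$ of $Y$, and the tube contains at least the fraction $c$ of the volume.*

The second statement follows from the first, because the normal exponential map does not increase volume. For the first we may assume $r<\pi/4$.

We claim that two different segments of length $r$ from $Y$ have a common end $q$. If a normal segment of length $r$ ends on a hyperline that does not contain it, rotate it about that hyperline. If there is no such segment, the local join structure shows that the exponential map is a local isometry near the boundary of the model tube. By the maximality of $r$, it is then not injective on that boundary.

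The two segments are opposite at $q$. Otherwise chords between them near $q$ would lie in the open tube, and their ends would coincide in the model.

Take any point $y$, and put $b'=d(q,\Gamma y)$. One of the two segments, say $[qp]$ with $p\in Y$, makes an angle at most $\pi/2$ with a shortest path from $q$ to $\Gamma y$. We may assume $p\in S$. By Toponogov's theorem, $b=d(p,\Gamma y)$ satisfies

$$\cos b\ge\cos r\cos b' .$$

Choose a shortest path from $p$ to $\Gamma y$. Let $\phi$ be its angle with $S$, taken to be $\pi/2$ if $S$ is finite, and put $\nu=\sin b\sin\phi$. After applying an element of $\Gamma_W$, its normal direction is within $\vartheta=\operatorname{diam}L_t$ of the direction of $[pq]$. Toponogov's theorem now gives

$$\cos b'\ge\cos b\cos r+\nu\cos\vartheta\sin r .$$

Together the two inequalities give $\nu\cos\vartheta\le\cos b\tan r$. By lemma 3.4, $\cos\vartheta$ is bounded below by a positive constant. Hence $b\le\pi/2$ and $\nu\le Cr$. Finally, comparison along the geodesic $S$ gives $d(y,Y)\le\arcsin\nu$. $\Box$

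## 3.3 Almost parallel tensors

Let $\mathbb T$ be an orthogonal representation of $SO(V)$. For $Q\in\mathbb T$, let $\mathcal P(Q)$ be the family of planes of the oblique rotations that fix $Q$. A section of the flat bundle associated with $E$ and $\mathbb T$ determines an $SO(V)$-orbit in $\mathbb T$ at each point.

**Lemma 3.6.** *Let $t_j\to t_\infty\in(0,T]$. Let $Q_j$ be uniformly bounded $H^1$ sections of this bundle over $\Sigma_{t_j}$, with $\operatorname{avg}|\nabla Q_j|^2\to0$. Then a subsequence converges in mean to the orbit of a single tensor $Q$, and $\mathcal P(Q)$ is irreducible in $V$.*

By lemma 3.2 we may assume that $\Gamma$ is generated by rotations. We have $\lambda_1(\Sigma_t)\ge\lambda_1(\Sigma_0)$. Apply the Poincaré inequality to finitely many invariant polynomials that separate orbits. This gives the subsequence and the tensor $Q$. We prove the last assertion by induction on $m$.

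For $m=2$, the circle has length $\alpha_j$, bounded away from $\pi$. The lift of $Q_j$ to $\mathbb R$ is nearly constant on $[0,\pi]$, and translation by $\alpha_j$ rotates it through $\alpha_j$. Suitable multiples of the $\alpha_j$ converge to an angle in $(0,\pi)$. So $Q$ is fixed by an oblique rotation.

Now let $m\ge3$.

*The position vector equidistributes.* We claim that for every continuous invariant function $\Phi$ on $\mathbb T\times S(V)$,

$$\operatorname{avg}\Phi(Q_j,x)\longrightarrow\operatorname{avg}_{y\in S(V)}\Phi(Q,y).\tag{3.1}$$

By approximation, we may assume that $\Phi$ is a polynomial, harmonic and homogeneous of degree $d$ in the second variable. The case $d=0$ is clear. For $d>0$, take the spherical gradient of $\Phi$ in the second variable and evaluate it at $(Q_j,x)$. This is an $H^1$ vector field on $\Sigma_{t_j}$ with divergence

$$-d(d+m-2)\,\Phi(Q_j,x)+O(|\nabla Q_j|).$$

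The divergence has integral zero, and (3.1) follows.

*The stabilizer of $Q$ acts irreducibly on $V$.* Otherwise it fixes a non-zero traceless quadratic form. This form is the value at $Q$ of a smooth equivariant map $\Psi$ from $\mathbb T$ to quadratic forms. By (3.1), the functions $\Psi(Q_j)(x,x)$ have means tending to $0$ and Rayleigh quotients tending to $2m$. This contradicts lemma 3.4.

*There is a large block.* By lemma 3.5 and Fubini's theorem, on most slices of the tube the sections $Q_j$ have small mean square gradient and are close in mean to the orbit of $Q$. A slice, divided by $\Gamma_W$, is $L_{t_j}$ scaled by $\sin\rho\le1$. Over it, $E$ is the sum of the flat bundle of $L_{t_j}$ and the trivial bundle $W^\perp$.

By induction, any limit of the $Q_j$ along such slices, taken in frames adapted to $W\oplus W^\perp$, is fixed by oblique rotations whose planes are irreducible in $W$. Thus $\mathcal P(Q)$ has a block of dimension at least $\dim W$.

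The stabilizer of $Q$ permutes the blocks and is irreducible. So the blocks have equal dimensions and span $V$. If $\dim W>m/2$, there is only one block, and we are done.

*Great circle links.* It remains to treat the case where $m=4$ and every choice of $W$ is a plane. Then the hyperlines meet $S^3$ in a great circle link, and each component can serve as $S$. Suppose that $\mathcal P(Q)$ consists of two orthogonal planes $P_1$ and $P_2$.

If $t_\infty<T$, a subsequence of the $Q_j$ converges to a parallel section over $\Sigma_{t_\infty}$. The holonomy of that space is generated by oblique rotations, and these fix $Q$. So it preserves $P_1$ and $P_2$. Writing $x_i$ for the component of $x$ in $P_i$, we get an eigenfunction $|x_1|^2-|x_2|^2$ with eigenvalue $2m$. This contradicts lemma 3.4.

If $t_\infty=T$, we claim that $r(t)\to0$ for some component. By lemma 3.5, $r(t)$ is comparable to $\max d_t(\cdot,Y)$, which is non-increasing. So if the claim fails, all the tube radii are bounded below for $t\ge t_1$.

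The tube around a component of length $\ell$ has volume $\pi e^{-t}\ell\sin^2r$. Therefore $A$ is bounded. Since the volume tends to zero, $T=\infty$. Choose two components whose planes are not orthogonal. The smallest rotation about the first carries the second to a different component. By Toponogov's theorem it moves each point by at most $\pi e^{-t}$. So the tube radius of the second tends to zero after all, and the claim is proved.

Use such a component as $S$. In every limit along slices as above, $W$ is $P_1$ or $P_2$. The position vector is within $r$ of $W^\perp$. Let $\Phi$ be a continuous invariant function with $\Phi(Q,y)=|y_1||y_2|$. Then $\Phi(Q_j,x)$ tends to zero in measure on the tubes, which carry a fixed fraction of the volume. This contradicts (3.1), since $|y_1||y_2|$ vanishes only on a null set of $S^3$. $\Box$

## 3.4 All lengths tend to zero

**Theorem 3.7.** *If $\mathcal P$ is irreducible in $V$, then $d_t\le\epsilon(t)\,d_0$, where $\epsilon(t)\to0$ as $t\to T$.*

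We may assume $m\ge3$. By (2.3) and theorem 2.8(3), $\int_0^TA=\infty$. So it suffices to show that $\kappa/A$ is bounded below by a positive constant near $T$.

Suppose that $\kappa/A\to0$ along a sequence $t_j\to T$. For each fixed $\delta>0$, lemma 3.3 gives

$$\int_\delta^1\operatorname{avg}\big(\sec Q_\rho+|\nabla Q_\rho|^2\big)\,\frac{d\rho}\rho\le C+o(1).$$

The measure $d\rho/\rho$ has infinite mass. So we can choose $\rho_j$ for which this average tends to zero. Apply lemma 3.6 to the sections $Q_{\rho_j}$. The limit $Q$ is a non-zero element of $\mathcal R$ with $\sec Q=0$, and $\mathcal P(Q)$ is irreducible. This contradicts lemma 3.1, applied to the image of $Q$. $\Box$

# Chapter 4. Ramifications

In this chapter we lift the deformation to the universal branched cover and prove the conjecture.

## 4.1 Short homotopies

We call a homotopy of paths with fixed ends *short* if the lengths of its paths are bounded by a constant less than $\pi$. The following lemma is a form of Bowditch's principle [Bow95].

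**Lemma 4.1.** *Let $X$ be a spherical complex with finitely many shapes, whose links are CAT(1). Suppose two paths of length at most $\ell<\pi$ are joined by a short homotopy. Then they are joined by a homotopy through paths of length at most $\ell$. If both are local geodesics, they coincide.*

Balls of a fixed radius in $X$ are CAT(1). Fix $L<\pi$ bounding the lengths in the homotopy. We use the patchwork theorem [AKP24, Chapter 9]. If a local geodesic has length at most $L$, then any two points near its ends are joined by exactly one local geodesic near it. This geodesic depends continuously on the two points, and its length is a $1$-Lipschitz function of each. The neighborhoods involved have sizes depending only on $L$ and $X$.

A path $\beta:[0,1]\to X$ of length at most $L$ therefore determines a continuous family of local geodesics $\gamma_s$ from $\beta(0)$ to $\beta(s)$. Each is no longer than $\beta|_{[0,s]}$. Following $\gamma_s$ by the rest of $\beta$ gives a homotopy from $\beta$ to $\gamma_1$, through paths no longer than $\beta$. If $\beta$ is a local geodesic, then $\gamma_1=\beta$. By local uniqueness, $\gamma_1$ does not change during the given homotopy. Both statements follow. $\Box$

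## 4.2 Finite groups

Let $\Gamma\subset SO(V)$ be finite. Remove the hyperlines from the cone over $\widehat\Sigma_t$, take the universal cover, and complete it. The result is the cone over a spherical complex $X_t=X_t(\Gamma)$ with finitely many shapes. The $X_t$ are metrics on a single space. They satisfy the distance inequalities of (2.3) and, when it applies, theorem 3.7.

Near a point $y$, the local complement of the hyperlines is $\pi_1$-injective in the whole complement. Indeed, its further inclusion into the complement of only those hyperlines that pass through $y$ is a homotopy equivalence. So by theorem 2.8(2), the link of a point of $X_t$ over $y$ is $X_t(\Gamma_y)$, where $\Gamma_y$ acts on $y^\perp$.

**Theorem 4.2.** *For every finite $\Gamma\subset SO(V)$ and every $t\in[0,T)$, the space $X_t$ is CAT(1). It is contractible if $\Gamma$ has a hyperline.*

We use induction on $m$. If there are no hyperlines, $X_t$ is a round sphere. If $m=2$ and there is a hyperline, it is a line. If $\mathcal P$ is not irreducible in $V$, lemma 3.2 shows that $X_t$ is a join of spaces covered by the induction hypothesis.

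So suppose that $m\ge3$ and $\mathcal P$ is irreducible. The links of $X_t$ are CAT(1) by induction. The space $X_t$ is simply connected, since every loop can be pushed off the branch locus.

Suppose $X_s$ is not CAT(1). A spherical complex with finitely many shapes and CAT(1) links that is not CAT(1) contains an isometrically embedded circle of length less than $2\pi$ [BH99, II.5.4]. Divide such a circle into two arcs of length $\ell<\pi$. For all $t\ge s$, both arcs have length at most $\ell$ in $X_t$.

Let $I$ be the set of $t\in[s,T)$ for which the two arcs are joined by a short homotopy in $X_t$. By lemma 4.1, $s\notin I$. By the same lemma, whenever $t\in I$ the homotopy can be chosen with lengths at most $\ell$. The metrics vary continuously in the bi-Lipschitz sense, so $I$ is both open and closed. Hence $I$ is empty.

However, the arcs are joined by a Lipschitz homotopy, because $X_s$ is simply connected. By theorem 3.7, this homotopy is short for $t$ close to $T$. This is a contradiction.

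Finally, any compact subset has diameter less than $\pi/2$ in $X_t$ for $t$ close to $T$. Since $X_t$ is CAT(1), the subset contracts along geodesics. So all homotopy groups vanish, and the complex is contractible. $\Box$

## 4.3 Discrete groups

**Theorem 4.3.** *Let $\Gamma$ act properly discontinuously on $\mathbb R^m$ by orientation-preserving isometries. Then $\mathrm{Ram}_\Gamma$ is CAT(0), and the inclusion $\widetilde M_\Gamma\to\mathrm{Ram}_\Gamma$ is a homotopy equivalence. In particular, $M_\Gamma$ is aspherical.*

As in section 4.2, the local complements are $\pi_1$-injective in $M_\Gamma$. So a point of $\mathrm{Ram}_\Gamma$ over $y$ has a neighborhood isometric to a ball about the tip of the cone over $X_0(\Gamma_y)$. Here the finite group $\Gamma_y$ acts on the tangent space at $y$. By theorem 4.2, this cone is CAT(0). The space $\mathrm{Ram}_\Gamma$ is complete and simply connected, so it is CAT(0) by the Cartan–Hadamard theorem [BH99, II.4.1].

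For the second statement we use Allcock's lemma ([All13, Lemma 6.2], in the form given in [PP16]). Deleting a subcomplex of positive codimension from a pure simplicial complex does not change the homotopy type, provided each deleted simplex has contractible link.

Triangulate $\mathbb R^m$ so that the hyperlines form a subcomplex, and lift the triangulation. The link of a simplex of the branch locus is $X_0(G)$, where $G$ is the pointwise stabilizer of its image, acting on the normal space. The group $G$ has a hyperline, so this link is contractible by theorem 4.2. Thus the inclusion is a homotopy equivalence, and $\widetilde M_\Gamma$ is contractible. $\Box$

The same proof applies to a discrete orientation-preserving group of isometries of real hyperbolic space. In that case the ramification is CAT($-1$), and the complement of the codimension-two fixed subspaces is again aspherical.
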